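# Euclidean space is within bounded additive error of an unweighted graph of degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a graph on $\mathbb Z^n$, with maximum degree three and all edges of length one, whose metric differs from the Euclidean metric by at most a constant. The same holds for every norm whose unit sphere is $C^2$ and positively curved. Burago and Ivanov obtained bounded error in the Euclidean plane using real edge lengths. Our theorem answers their question about higher dimensions. For $n=2$ it answers a question of Benjamini, Erdős, Kleiner, Kozma, Pach and Schramm.

## 1. Introduction

### Previous results

Burago and Ivanov [3] constructed a bounded-degree graph on $\mathbb Z^2$, with real edge lengths between two positive constants, whose metric is within an additive constant of the Euclidean metric. They left open whether such a graph exists for $\mathbb R^3$, and whether in the plane all edges can have length one.

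The second question is older. Pach and Tardos [7] attribute it to Benjamini, Erdős, Kleiner, Kozma, Pach and Schramm, and record it as open in September 2026; see also [1]. For points at Euclidean distance $\ell$ in the plane, the following was known.

- Pach, Pollack and Spencer [6] constructed, for each $\varepsilon>0$, an unweighted graph with error at most $\varepsilon\ell+O_\varepsilon(1)$.
- Radin and Sadun [8] obtained error $o(\ell)$ for the edge network of the pinwheel tiling.
- Cai, Chen, Du, Filtser, Pettie and Skora [4] obtained error $O(\ell^{8/9})$ by weighting the square grid.
- Pach and Tardos [7] constructed an unweighted graph on $\mathbb Z^2$ with distances between $\ell-O(1)$ and $\ell+o(\ell^{5/6})$. Their graph is also planar.

The last bound is the best I know of for unweighted graphs. I know of no earlier bounded-error result for Euclidean space of dimension at least three, even with real edge lengths.

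### The new result

**Theorem 1.** *Let $n\ge2$. Let $\|\cdot\|$ be a norm on $\mathbb R^n$ that is $C^2$ away from the origin, with Hessian of rank $n-1$ at every nonzero point. Then there are a simple unweighted graph $\Gamma$ with vertex set $\mathbb Z^n$ and maximum degree three, and a constant $C$, such that*
$$\bigl|\,d_\Gamma(p,p')-\|p-p'\|\,\bigr|\le C\qquad\text{for all }p,p'\in\mathbb Z^n .$$

The Euclidean norm satisfies the hypothesis, so both questions have positive answers.

The graph is not claimed to be planar. Benjamini [2] proved a logarithmic lower bound on the error for unweighted plane graphs satisfying a natural ordering hypothesis.

### Outline

We treat one coordinate as time and work with directed graphs. The proof is an induction on scales in which no constant deteriorates.

Suppose a graph is accurate up to some distance. We magnify it, stretching time more than space. This extends the range of accuracy and divides the error by $8$. It also multiplies the density of the graph in position–velocity space by a factor depending only on the dimension.

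We restore the density by letting routes of different velocities share vertices. Sharing lets a path transfer between routes, and repeated transfers might accumulate small gains into a large shortcut. To prevent this, the sharing follows a periodic timetable indexed by a free product of cyclic groups. Any sequence of transfers that returns to its original velocity class is then expensive. This is Lemma 6, the main new ingredient.

From [3] we take the use of layers and convex duality, the joining of finitely many directional graphs by long edges, and the idea of the final reduction to degree three. Hierarchies of long straight routes appear in [4, 7]. The only nonelementary tool is the Lovász local lemma [5], in this standard form: if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $\delta$ of the others, and $ep(\delta+1)\le1$, then with positive probability none of them occurs.

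## 2. Networks

### 2.1. Cost functions

Fix $d\ge1$ and $\kappa\ge1$. Throughout, $|\cdot|$ is the maximum norm. We write points of $\mathbb R^{1+d}$ as $(t,x)$, and call $t$ the *time* and $x$ the *position*. For a $C^1$ function $L\colon\mathbb R^d\to\mathbb R$, put
$$B(v,w)=L(v)-L(w)-\nabla L(w)\cdot(v-w),\qquad \lambda_w(t,x)=tL(w)+\nabla L(w)\cdot(x-tw).$$

Let $\mathcal L=\mathcal L(d,\kappa)$ be the class of $L$ such that, for all $v,w,y\in\mathbb R^d$,
$$B(v,w)\ge\kappa^{-1}|v-w|^2,\qquad |(\nabla L(v)-\nabla L(w))\cdot y|\le\kappa|v-w|\,|y|. \tag{1}$$
The second inequality implies $B(v,w)\le\kappa|v-w|^2$. Each $\lambda_w$ is linear, and
$$(\lambda_v-\lambda_w)(t,tv+y)=tB(v,w)+(\nabla L(v)-\nabla L(w))\cdot y. \tag{2}$$

For $u>0$ let $L^u(v)=u^2L(v/u)$. If $L\in\mathcal L$, then $L^u\in\mathcal L$. With superscripts indicating the function used, for every $\theta>0$ we have
$$\lambda^L_w(\theta u^2t,\theta ux)=\theta\,\lambda^{L^u}_{uw}(t,x). \tag{3}$$

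### 2.2. Definitions

A *network* is a countable directed graph, possibly with parallel edges. Each vertex $a$ has a *location* $z(a)=(t(a),x(a))$, each edge $e$ has a real *cost* $c(e)$, and time strictly increases along edges. Distinct vertices may share a location. Until Section 4, all paths are directed.

For a path $\gamma$ from $a$ to $b$ and for $w\in\mathbb R^d$, the *reduced cost* is
$$c_w(\gamma)=c(\gamma)-\lambda_w(z(b)-z(a)).$$
It is additive under concatenation. The network has *defect at most $\eta$* if $c_w(\gamma)\ge-\eta$ for all $\gamma$ and $w$.

If $z(b)-z(a)=(t,tv)$ with $t>0$, we call $t$ the *duration* of $\gamma$ and $v=v(\gamma)$ its *velocity*. By (2),
$$c_v(\gamma)=c(\gamma)-tL(v),\qquad c_w(\gamma)=c_v(\gamma)+tB(v,w). \tag{4}$$
So defect at most $\eta$ implies $c_w(\gamma)\ge tB(v,w)-\eta$.

The network is *$q$-integral* if there is a real function $\phi$ on the vertices, called a *phase*, such that $c(e)+\phi(b)-\phi(a)\in q\mathbb Z$ for every edge $e\colon a\to b$.

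We use the following operation twice. Move each vertex $a$ by a vector $\zeta(a)$, and add $\psi(b)-\psi(a)$ to the cost of each edge $a\to b$, where $\psi$ is a real function on the vertices. Then $\phi-\psi$ is a phase for the new costs. The reduced cost of a path from $a$ to $b$ changes by
$$h_w(b)-h_w(a),\qquad\text{where } h_w(a)=\psi(a)-\lambda_w(\zeta(a)). \tag{5}$$

**Definition.** Given constants $m,r,q,\eta,E$, a network is *good for $L$ with horizon $N$* if each vertex $a$ carries a *heading* $v(a)\in\mathbb R^d$ and the following hold.

- **(G1)** All times are integers and all edges have duration $1$. In-degrees and out-degrees are at most $m$. If $e$ is incident with $a$, then $|v(e)-v(a)|\le1$.
- **(G2)** Every *cell* $\{t\}\times(x+[0,1)^d)\times(v+[0,1)^d)$, where $(t,x,v)\in\mathbb Z^{1+2d}$, contains at most $r$ vertices. Here a vertex $a$ is regarded as the point $(t(a),x(a),v(a))$.
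- **(G3)** The network is $q$-integral and has defect at most $\eta$.
- **(G4)** For each $(t,x,v)\in\mathbb Z^{1+2d}$ there is a distinguished vertex $[t,x,v]$, called a *terminal*, with location $(t,x)$ and heading $v$. If $1\le\ell\le N$ and $w=(x'-x)/\ell$ satisfies $|w-v|\le1$, then some path from $[t,x,v]$ to $[t+\ell,x',v]$ has $c_w\le E$.

**Proposition 2.** *There are positive constants $m,r,q,\eta,E$, depending only on $d$ and $\kappa$, with $1/q\in\mathbb N$, such that every $L\in\mathcal L$ has good networks with arbitrarily large horizon.*

### 2.3. A finite group, and the constants

For integers $m,P\ge2$, let $F$ be the free product of cyclic groups $\langle g_t\rangle$ of order $m$, indexed by $t\in\mathbb Z/P$. A *letter of index $t$* is a nontrivial power of $g_t$. Each element of $F$ is uniquely a *reduced word*, that is, a product of letters in which consecutive letters have different indices. Its *length* is the number of letters. Let $\chi\colon F\to\mathbb Z/m$ be the homomorphism sending every $g_t$ to $1$.

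The next lemma is a form of the classical residual finiteness of $F$.

**Lemma 3.** *There is a finite quotient $\Omega$ of $F$ through which $\chi$ factors, and in which every nontrivial element of length at most $P$ remains nontrivial.*

*Proof.* Let $F_0$ be the finite set of elements of length at most $P$. Let $g_t$ act by right multiplication on each coset $f\langle g_t\rangle$ contained in $F_0$, and let it fix the other points of $F_0$. This defines a right action of $F$ on $F_0$. By induction on length, each $f\in F_0$ sends $1$ to $f$. Take the quotient of $F$ by the intersection of $\ker\chi$ with the kernel of this action. ∎

We choose the constants in the following order.

1. Put $m=512\cdot384^d$, $D=2m$, $\eta=24\kappa^3D$ and $\mu=1/(16\kappa m^2)$.
2. Choose $q$ with $1/q\in\mathbb N$ and $40\kappa^3q\le\mu$.
3. Choose an integer $P\ge8\eta/\mu$. Take $\Omega$ from Lemma 3, and let $Q$ be its order.
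4. Choose an integer $T\ge\max(P,\,256\kappa Q^2\eta)$.
5. Choose a positive multiple $k$ of $D$ so large that $u=8k$ and $K=8k^2$ satisfy
$$u\ge4Q(20D+2),\qquad K\ge8mDT,\qquad K\ge2DT\eta/q .$$
6. Put $M=8(2u)^d$, $R=M+6k+8$ and $E=2\bigl(10\kappa(R+2K)+2\eta+11\kappa\bigr)$.
7. Choose $r\ge2M$ large enough for Lemma 5 below.

None of the other constants depends on $r$.

## 3. Proof of Proposition 2

Let $L\in\mathcal L$, and let $G$ be good for $L^u$ with horizon $N$. In five steps we build a network that is good for $L$ with horizon $KN$. The base case of the induction is supplied in Step 5.

### Step 1. Splitting and perturbing the vertices

In this step $B$, $\lambda_w$ and $c_w$ refer to $L^u$.

The edges of $G$ between two consecutive times form a bipartite multigraph of maximum degree at most $m$. Colour them greedily with the colours $0,\dots,D-1$, so that edges of this multigraph with a common endpoint have different colours.

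Replace each vertex $a$ by a directed path
$$a_{1-D}\to\dots\to a_0\to\dots\to a_{D-1}$$
with edges of cost zero. Replace each edge $e\colon a\to b$ of colour $i$ by an edge $a_i\to b_{i+1-D}$ of cost $c(e)$. In-degrees and out-degrees are now at most $2$. Every path of $G$ from $a$ to $b$ lifts to a path from $a_0$ to $b_0$. Every new path projects to a path of $G$, possibly with no edges.

Initially give $a_i$ the location, heading and phase of $a$. For each new vertex $\alpha=a_i$ take *parameters*
$$\tau_\alpha\in K^{-1}\mathbb Z\cap[0,\tfrac1{2D}),\qquad y_\alpha\in\tfrac qk\mathbb Z^d\cap[0,1)^d,$$
to be chosen in Step 3. Put $s_\alpha=i/D+\tau_\alpha$, and apply operation (5) with
$$\zeta(\alpha)=(s_\alpha,\;s_\alpha v(a)+y_\alpha),\qquad \psi(\alpha)=\lambda_{v(a)}(\zeta(\alpha)).$$
The result is a $q$-integral network $G_1$. We call its edges *tracks* and draw them as straight segments. Their durations lie between $1/(2D)$ and $3/(2D)$.

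**Lemma 4.** *For every choice of parameters, $G_1$ has defect at most $4\eta$.*

*Proof.* For $\alpha=a_i$, formula (2) gives
$$h_w(\alpha)=s_\alpha B(v(a),w)+(\nabla L^u(v(a))-\nabla L^u(w))\cdot y_\alpha. \tag{6}$$
Suppose $|v-v(a)|\le1$. By (1), $|B(v(a),w)-B(v,w)|\le\kappa(1+|v-w|)$. Hence
$$|h_w(\alpha)-s_\alpha B(v,w)|\le2\kappa(1+|v-w|). \tag{7}$$
Minimizing a quadratic in $|v-w|$ shows that, for every $v$,
$$\Phi(v):=\frac{B(v,w)}{2D}-4\kappa(1+|v-w|)\ge-4\kappa-8\kappa^3D\ge-\frac\eta2 .$$

Let $\gamma$ be a nontrivial path from $\alpha=a_i$ to $\beta=b_j$, with projection $\bar\gamma$. Then $c_w(\gamma)=c_w(\bar\gamma)+h_w(\beta)-h_w(\alpha)$, and $\gamma$ has duration at least $1/(2D)$. We apply (4) and (7) in three cases.

- If $\bar\gamma$ has no edges, the duration of $\gamma$ is $s_\beta-s_\alpha$. So $c_w(\gamma)\ge\Phi(v(a))$.
- If $\bar\gamma$ is one edge $e$, the duration of $\gamma$ is $1+s_\beta-s_\alpha$. So $c_w(\gamma)\ge-\eta+\Phi(v(e))$.
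- Otherwise, let $e$ and $e'$ be the first and last edges of $\bar\gamma$. Splitting them off gives $c_w(\bar\gamma)\ge B(v(e),w)+B(v(e'),w)-3\eta$. Both $1-s_\alpha$ and $1+s_\beta$ are at least $1/(2D)$. So $c_w(\gamma)\ge-3\eta+\Phi(v(e))+\Phi(v(e'))$.

In each case $c_w(\gamma)\ge-4\eta$. ∎

Consider a track starting at $a_i$, and the line through $z(a)$ with velocity $v(a)$. The starting position of the track deviates from this line by at most $1$. If the track comes from $e\colon a\to b$ and ends at $\beta$, its final deviation is
$$(v(e)-v(a))+s_\beta(v(b)-v(a))+y_\beta,$$
which has norm at most $4$. If it ends at $a_{i+1}$, its final deviation is at most $1$. Thus every point $(t,x)$ of the track, and the velocity $v$ of the track, satisfy
$$|x-x(a)-(t-t(a))v(a)|\le4,\qquad |v-v(a)|\le10D. \tag{8}$$
The headings of both endpoints are within $2$ of $v(a)$.

### Step 2. Rescaling, covering and subdividing

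Map locations by $(t,x)\mapsto(Kt,kx)$. Divide headings by $u$, and divide costs and phases by $8$. Velocities are then divided by $u$ as well. From now on, reduced costs refer to $L$ unless stated otherwise.

By (3) with $\theta=1/8$, the new $c_w$ is one eighth of the old $c_{uw}$. So the defect is at most $\eta/2$. All times are integers, and every track has duration at least $K/(2D)$.

For a track $e\colon\alpha\to\beta$ we now have $c(e)+\phi(\beta)-\phi(\alpha)=n_eq/8$ with $n_e\in\mathbb Z$. To restore $q$-integrality, replace each vertex $\alpha$ by eight copies $(\alpha,j)$, $0\le j<8$. They have the location and heading of $\alpha$, and phases $\phi(\alpha)+jq/8$. Replace $e$ by the eight tracks
$$(\alpha,j)\to(\beta,\ (j-n_e)\bmod8),$$
each of cost $c(e)$. This covering network is $q$-integral. Paths lift and project with unchanged reduced costs.

Finally, subdivide each track at all integer times, sharing its cost equally among the pieces. Give each subdivision vertex the velocity of its track as heading, and extend the phase along each track. Call the resulting $q$-integral network $G_2$.

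The defect of $G_2$ is still at most $\eta/2$. A path within one track has a fraction of the reduced cost of that track. For any other path, the reduced cost is an affine function of the fractions of its first and last tracks that it uses. When these fractions are $0$ or $1$, it is the reduced cost of a path of the unsubdivided network, so the bound follows by convexity.

Applying (4) to a whole track and dividing by its duration gives, for every edge $e$ of $G_2$,
$$c_w(e)\ge B(v(e),w)-\frac{\eta D}K\ge B(v(e),w)-\frac q{2T}. \tag{9}$$
By (8), the velocity of each edge is within $(10D+2)/u\le1/2$ of the headings of its endpoints.

Call a vertex of $G_2$ *free* if it lies on a track at time distance at least $T$ from both ends of that track.

### Step 3. Spreading the tracks evenly

Enumerate the fibres of $\chi\colon\Omega\to\mathbb Z/m$ as $\chi^{-1}(i)=\{\omega_{i,l}:0\le l<Q/m\}$, for $0\le i<m$.

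Cut each velocity cube $j+[0,1)^d$, $j\in\mathbb Z^d$, perpendicular to the first axis into $2m$ equal half-open slabs. Cut each slab in the same direction into $2Q/m$ equal *slices*. Number the slabs, and the slices within each slab, consecutively from zero.

For $\epsilon,\epsilon'\in\{0,1\}$, slice $2l+\epsilon'$ of slab $2i+\epsilon$ receives the *family* $(j,\epsilon,\epsilon')$ and the *label* $\omega_{i,l}$. Each family has exactly one slice with each label. If $v,v'$ belong to the same family and have labels $\omega,\omega'$, then
$$\omega\ne\omega'\ \Rightarrow\ |v-v'|\ge\frac1{4Q},\qquad \chi(\omega)\ne\chi(\omega')\ \Rightarrow\ |v-v'|\ge\frac1{2m}. \tag{10}$$

A *bin* is a set $\{t\}\times X\times V$, where $t\in\mathbb Z$, $X$ is a half-open cube of the grid $q\mathbb Z^d$, and $V$ is a slice. The bins partition the cells.

**Lemma 5.** *If $r$ is large enough in terms of the other constants, the parameters can be chosen so that:*

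*(a) every bin contains at most $mrq^d/(16Q)$ vertices of $G_2$;*

*(b) every cell contains at most $r/4$ non-free vertices of $G_2$.*

*Proof.* Choose all parameters independently and uniformly. We work in the coordinates of Step 1. There a bin or cell corresponds to a set $\Sigma=\{t\}\times X\times V$. Here $t\in K^{-1}\mathbb Z$, the cube $X$ has side $q/k$ or $1/k$, and all sides of the box $V$ are at least $u/(4Q)\ge20D+2$. Moreover
$$\operatorname{vol}X\cdot\operatorname{vol}V=8^d\nu,$$
where $\nu=q^d/(4Q)$ for a bin and $\nu=1$ for a cell.

Call a track of $G_1$ starting at $a_i$ *eligible* for $\Sigma$ if
$$t-\tfrac3{2D}\le t(a)+\tfrac iD\le t,\qquad \operatorname{dist}(v(a),V)\le10D,\qquad \operatorname{dist}\bigl(x(a)+(t-t(a))v(a),\,X\bigr)\le4 .$$
Eligibility does not depend on the parameters. By (8) and the sentence following it, only eligible tracks can contribute vertices to $\Sigma$.

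*Counting eligible tracks.* The first condition allows at most four pairs $(t(a),i)$, and it implies $|t-t(a)|\le2$. The second allows at most $2^d\operatorname{vol}V$ unit grid cubes for $v(a)$. Given $t(a)$ and that cube, the third confines $x(a)$ to a cube of side $11$, which meets at most $12^d$ unit grid cubes. By (G2), and since out-degrees in $G_1$ are at most $2$, there are at most $8\cdot24^d\,r\operatorname{vol}V$ eligible tracks.

*Expectations.* Condition on all the $\tau_\alpha$. If a track $\alpha\to\beta$ is present at time $t$, its position at that time is a fixed vector plus $(1-\theta)y_\alpha+\theta y_\beta$, for a fixed $\theta\in[0,1]$. One of the two coefficients is at least $1/2$. Condition also on the variable with the other coefficient. Since the side of $X$ is a multiple of $q/k$, the position lies in $X$ with probability at most $2^d\operatorname{vol}X$.

For a bin, let $Z_\Sigma$ count the eligible tracks meeting $\{t\}\times X$. Then
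$$\mathbb EZ_\Sigma\le8\cdot384^d\,r\nu=mr\nu/64=:b_\Sigma .$$

For a cell, let $Z_\Sigma$ count only those of these tracks that have an endpoint at time distance less than $T/K$ from $t$. This extra condition depends only on the $\tau_\alpha$. Each endpoint time is uniform on $K/(2D)$ values, so the condition has probability at most $8DT/K\le1/m$. Thus for a cell
$$\mathbb EZ_\Sigma\le r/64=:b_\Sigma .$$

Each track has eight lifts. So (a) and (b) hold if $Z_\Sigma\le2b_\Sigma$ for every $\Sigma$.

*Concentration.* The variable $Z_\Sigma$ is a sum of indicators, one for each eligible track. Each indicator depends only on the parameters of the two endpoints of its track. A track shares an endpoint with at most six others, so $\operatorname{Var}Z_\Sigma\le7\,\mathbb EZ_\Sigma$. Chebyshev's inequality gives
$$\mathbb P(Z_\Sigma>2b_\Sigma)\le7/b_\Sigma .$$
This tends to $0$ as $r\to\infty$, uniformly in $\Sigma$.

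*Dependence.* Suppose $Z_\Sigma$ and $Z_{\Sigma'}$ involve a common parameter, where $\Sigma'=\{t'\}\times X'\times V'$. Then they have eligible tracks, starting at some $a_i$ and $a'_{i'}$, with a common endpoint. The vertices $a,a'$ of $G$ are equal, are adjacent, or have a common out-neighbour.

Fix $v\in V$. By eligibility and (G1), the three quantities
$$|t-t'|,\qquad \operatorname{dist}(V,V'),\qquad \operatorname{dist}(X+(t'-t)v,\;X')$$
are bounded in terms of $D$ and $u$. So for each $\Sigma$, the number of such $\Sigma'$ is bounded independently of $r$.

For large $r$, the local lemma therefore shows that any finite set of the conditions $Z_\Sigma\le2b_\Sigma$ can be satisfied. Each parameter has finitely many values and each condition involves finitely many parameters. By compactness, all the conditions can be satisfied at once. ∎

Fix such parameters.

### Step 4. Sharing vertices

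Fix a time $t\in\mathbb Z$, a cube $X$ of the grid $q\mathbb Z^d$, a family, and a coset $\omega\langle g_t\rangle$ in $\Omega$. The index $t$ of $g_t$ is read modulo $P$. Since $\chi(g_t)=1$, the coset has $m$ elements, so these data determine $m$ bins.

Number the free vertices in each of these bins $1,2,\dots$, and identify the vertices that receive the same number. Do this for all choices of the data. Give each resulting class $\bar a$ the location of one of its members. Its heading is the centre of the unit velocity cube containing its family.

We adjust costs by operation (5). At non-free vertices put $\zeta=0$ and $\psi=0$. At a free vertex $a$ put
$$\zeta(a)=z(\bar a)-z(a),\qquad \psi(a)=\lambda_{v(a)}(\zeta(a))+\theta_a,$$
where $\theta_a\in[0,q)$ is chosen so that $\phi(a)-\psi(a)\in q\mathbb Z$. Call the resulting quotient network $G_3$.

The network $G_3$ is $q$-integral, with phase $0$ at every class. Its degrees are at most $m$. Edge velocities have changed by at most $2q\le1/2$, so (G1) holds. By Lemma 5(a), each cell contains at most
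$$q^{-d}\cdot4\cdot\frac Qm\cdot\frac{mrq^d}{16Q}=\frac r4$$
classes. By Lemma 5(b), it therefore contains at most $r/2$ vertices of $G_3$.

**Lemma 6.** *The network $G_3$ has defect at most $\eta$.*

*Proof.* The edges of $G_3$ are the edges of $G_2$. In this proof, velocities and headings always mean those in $G_2$.

Fix $w$. At non-free vertices $h_w=0$. At a free vertex $a$, (1) and (2) give
$$|h_w(a)|\le q(1+\kappa|v(a)-w|)\le q\bigl(2\kappa^3+B(v(a),w)\bigr). \tag{11}$$

Let $\gamma$ be a nontrivial path in $G_3$. Split it into maximal subpaths $\gamma_0,\dots,\gamma_p$ that are paths in $G_2$, and call these *rides*. Between consecutive rides there is a *transfer*, from a free vertex to a different free vertex of the same class.

A ride is *long* if it has at least $2T$ edges, and *short* otherwise. Let $S_i$ be the sum of $B(v(e),w)$ over all edges of $\gamma_i$ if it is short, and over its first $T$ and last $T$ edges if it is long. Put $\varepsilon_i=1$ for long rides and $\varepsilon_i=0$ for short ones.

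Apply (9) to the edges counted in $S_i$, and the defect bound of $G_2$ to the middle of a long ride. The reduced cost of $\gamma_i$ in $G_2$ is then at least $S_i-q-\varepsilon_i\eta/2$. By (11), each endpoint changes it by at most $q(2\kappa^3+S_i)$. So its reduced cost in $G_3$ is at least
$$(1-2q)S_i-5\kappa^3q-\frac{\varepsilon_i\eta}2\ \ge\ \frac{S_i}2-\frac\mu8-\frac{\varepsilon_i\eta}2 . \tag{12}$$
The following two claims pay for the two negative terms.

**Claim A.** *For $1\le i\le p$, we have $S_{i-1}+S_i\ge\mu$.*

At a transfer at time $t$, the family is unchanged and the label is multiplied on the right by a letter of index $t$. This changes $\chi$. By (10), one of the two velocities is at distance at least $1/(4m)$ from $w$. The claim follows from (1).

**Claim B.** *Suppose $i<j$, the rides $\gamma_i$ and $\gamma_j$ are long, and all rides between them are short. Then $S_i+\dots+S_j\ge4\eta$.*

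Put $s=j-i$. If $s\ge P$, Claim A gives the lower bound $P\mu/2\ge4\eta$. Assume $s<P$.

Each intermediate ride joins two free vertices and has fewer than $2T$ edges, so it lies in one track. The last $T$ edges of $\gamma_i$ also lie in one track, as do the first $T$ edges of $\gamma_j$. Let $v_0,\dots,v_s$ be the velocities of these successive tracks. They belong to one family. Let $\omega_0,\dots,\omega_s$ be their labels.

Suppose $\omega_s\ne\omega_0$. By (10), one of $v_0,v_s$ is at distance at least $1/(8Q)$ from $w$. Hence
$$S_i+S_j\ge\frac T{64\kappa Q^2}\ge4\eta .$$

Now suppose $\omega_s=\omega_0$. Let $t_1<\dots<t_s$ be the transfer times. Then $\omega_l$ is $\omega_0$ times the image of an element $f_l\in F$, where $f_0=1$ and $f_l$ is $f_{l-1}$ times a letter of index $t_l$. The element $f_s$ has length less than $P$ and is trivial in $\Omega$. By Lemma 3, $f_s=1$ in $F$.

Regard the reduced word $f_l$ as the current word during $[t_l,t_{l+1})$. A transfer at time $t$ does one of three things: it appends a letter, changes the exponent of the last letter, or deletes the last letter. In each case the letter concerned has index $t$ modulo $P$. Since $f_s=1$, every appended letter is eventually deleted. The time from its creation to its deletion is therefore a multiple of $P$.

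The total time during which the word has length at least one is the sum of the lifetimes of the letters in first position. The total time during which it has length at least two is the corresponding sum for the second position. Both are multiples of $P$. So the total time during which the word has length exactly one is a multiple of $P$. It is positive, since it includes $[t_1,t_2)$, so it is at least $P$.

Whenever $f_l$ has length one, $\chi(\omega_l)\ne\chi(\omega_0)$, and so $|v_l-v_0|\ge1/(2m)$. If $|v_0-w|\ge1/(4m)$, then $S_i\ge T\mu$. Otherwise, at least $P$ edges of the intermediate rides have velocity at distance at least $1/(4m)$ from $w$, and they contribute at least $P\mu$. Since $T\mu\ge P\mu\ge4\eta$, Claim B follows.

To finish, put $S=\sum S_i$ and $J=\sum\varepsilon_i$. Claim A gives $2S\ge p\mu$, and Claim B gives $2S\ge4\eta(J-1)$. Hence
$$\frac S2\ge\frac{p\mu}8+\frac{\eta(J-1)}2 .$$
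Summing (12) over the $p+1$ rides gives $c_w(\gamma)\ge-\mu/8-\eta/2\ge-\eta$. ∎

### Step 5. New terminals

Define a network $U$ with vertices $(t,x,v,i)\in\mathbb Z^{1+2d}\times\{1,\dots,M\}$. Such a vertex has location $(t,x)$, heading $v$ and phase $0$. Join it to $(t+1,x',v',i')$ whenever
$$|x'-x-v|\le1,\qquad |x'-x-v'|\le1,\qquad |i-i'|\le1 .$$
The cost of this edge is $L(x'-x)$ rounded up to a multiple of $q$. In-degrees and out-degrees are at most $3^{2d+1}<m$, and every edge satisfies $0\le c_w(e)\le\kappa|v(e)-w|^2+1$. The new terminals are the vertices $(t,x,v,1)$.

**Lemma 7.** *Let $\ell\ge1$ be an integer. In each of the following cases, $U$ contains a path from $(t,x,v,i)$ to $(t+\ell,x',v',i')$ with $c_w\le5\kappa\ell$:*

*(a) $v'=v$, $i'=i$, $x'-x=\ell w$ and $|v-w|\le1$;*

*(b) $\ell\ge R$, $|v-w|\le2$, $|v'-w|\le2$ and $|x'-x-\ell w|\le3k$.*

*Proof.* It suffices to find a path whose edge velocities are all within $2$ of $w$.

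In case (a), keep the heading $v$ and use steps in $v+\{-1,0,1\}^d$.

In case (b), choose $v^*\in\mathbb Z^d$ with $|v^*-w|\le1/2$, and use it as the heading at every intermediate vertex. By integrality, $|v-v^*|\le2$ and $|v'-v^*|\le2$. Take an integer first step within $1$ of both $v$ and $v^*$, and an integer last step within $1$ of both $v^*$ and $v'$. Since
$$|x'-x-\ell v^*|\le3k+\ell/2\le\ell-4,$$
the other $\ell-2$ steps can be chosen in $v^*+\{-1,0,1\}^d$ with the required sum. Since $\ell\ge M$, the last coordinate can be moved from $i$ to $i'$. ∎

In particular, $U$ is itself good for $L$ with horizon $1$. This is the base case of the induction.

For each terminal $a$ of $G$, call the eight copies of $a_0$ in $G_3$ *ports*. Ports are ends of tracks, so they are not free.

Each cell contains at most $M$ ports. Indeed, a port coming from $[t,x,v]$ has time $K(t+\tau)$, position $k(x+\tau v+y)$ and heading $v/u$. The cell determines $t$ and $\tau$. It leaves $u^d$ choices for $v$, and then at most $2^d$ choices for $x$.

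Number the ports within each cell. If $p$ is port number $i$ in the cell with corner $(t,x,v)$, add two edges
$$p^-:=(t-1,\,x-v,\,v,\,i)\ \longrightarrow\ p\ \longrightarrow\ p^+:=(t+1,\,x+v+\mathbf 1,\,v,\,i),$$
where $\mathbf 1=(1,\dots,1)$. The two velocities and the three headings all lie in $v+[0,1]^d$. Give each such *connecting edge* $e$ the cost $L(v(e))+\eta+\theta_e$, where $\theta_e\in[0,q)$ is chosen to preserve $q$-integrality.

Let $G_4$ consist of $G_3$, $U$ and the connecting edges. We check that it is good with horizon $KN$.

**(G1) and (G2).** Each port and each vertex of $U$ gains at most one incoming and one outgoing edge, so (G1) holds. Each cell contains at most $r/2+M\le r$ vertices.

**(G3).** Each maximal part of a path inside $G_3$ has reduced cost at least $-\eta$. Consecutive such parts are separated by a connecting edge, which has reduced cost at least $\eta$. Edges of $U$ have nonnegative reduced cost. So the defect is at most $\eta$.

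**(G4).** Consider terminals $(t,x,v,1)$ and $(t+\ell,x',v,1)$ with $1\le\ell\le KN$. Let $w=(x'-x)/\ell$, and suppose $|w-v|\le1$. If $\ell\le2R+4K$, Lemma 7(a) gives the required path.

Otherwise, let $s$ be the least integer with $Ks\ge t+R+1$, and let $s'$ be the greatest integer with $K(s'+1)\le t+\ell-R$. Then $2\le s'-s\le N$.

In the coordinates of $G$, the line through our two terminals has velocity $W=uw$. Choose $\xi,\xi'\in\mathbb Z^d$ within $1/2$ of its positions at times $s,s'$. Choose $v^*\in\mathbb Z^d$ within $1/2$ of $W$. The vector $W'=(\xi'-\xi)/(s'-s)$ satisfies
$$|W'-W|\le\frac1{s'-s}\le\frac12,\qquad |W'-v^*|\le1 .$$

By (G4) for $G$, some path from $a=[s,\xi,v^*]$ to $b=[s',\xi',v^*]$ has $c_{W'}\le E$, computed with $L^u$. By (4) it has $c_W\le E+\kappa$. By (6), its lift from $a_0$ to $b_0$ in $G_1$ has $c_W\le E+3\kappa$. After Step 2 we obtain a path between two ports $p_1,p_2$ with
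$$c_w\le(E+3\kappa)/8 .$$
Step 4 does not change this value, because $h_w$ vanishes at ports.

In the new coordinates, the positions of both ports deviate from the line by at most $2k$. Their headings are within $1/(2u)$ of $w$. So the headings of $p_1^-$ and $p_2^+$, and the velocities of the corresponding connecting edges, are within $2$ of $w$. Hence $p_1^-$ and $p_2^+$ deviate from the line by at most $2k+2\le3k$. Each of the two connecting edges has $c_w\le4\kappa+\eta+1$.

The time from the first terminal to $p_1^-$ lies in $[R,R+2K]$, and so does the time from $p_2^+$ to the second terminal. Lemma 7(b) supplies these two remaining pieces. The whole path has
$$c_w\le\frac E8+10\kappa(R+2K)+2\eta+11\kappa=\frac E8+\frac E2\le E .$$

Thus $G_4$ is good for $L$ with horizon $KN$. Since $L^u\in\mathcal L$ whenever $L\in\mathcal L$, induction on $j$ shows that every $L\in\mathcal L$ has a good network with horizon $K^j$. This proves Proposition 2. ∎

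## 4. Proof of Theorem 1

Put $d=n-1$. Choose one coordinate of $\mathbb R^n$ as time, and define
$$L(v)=\|(1,v)\|+\max\bigl(0,\|v\|_2-\sqrt d\,\bigr)^2,$$
where $\|\cdot\|_2$ is the Euclidean norm. Then $L(v)\ge\|(1,v)\|$, with equality when $|v|\le1$.

The Hessian of the given norm at $z\ne0$ has kernel $\mathbb Rz$ and is homogeneous of degree $-1$. So the first summand of $L$ has a bounded Hessian that is positive definite everywhere. The second summand is convex, has Lipschitz gradient, and has Hessian at least the identity where $\|v\|_2\ge2\sqrt d$. Hence $L\in\mathcal L(d,\kappa)$ for some $\kappa$. We use one $\kappa$ for all $n$ choices of the time coordinate, and take the constants from Proposition 2.

### 4.1. Undirected graphs with integer lengths

Let $\rho$ be a large integer, independent of $N$ and of the time coordinate. Put
$$\sigma=\rho^2/q\in\mathbb N,\qquad \eta'=\eta/q+1,\qquad E'=E/q+1 .$$
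Take a good network for $L^\rho$ with horizon $N$, and reduce its phases to $[0,q)$. Give each edge $e\colon a\to b$ the integer *length*
$$\operatorname{len}(e)=\bigl(c(e)+\phi(b)-\phi(a)\bigr)/q .$$
Place the network in $\mathbb R^n$ by the map $(t,x)\mapsto(\sigma t,\sigma x/\rho)$. By (4) and the defect bound, a directed path $\gamma$ with displacement $z$ in $\mathbb R^n$ satisfies
$$\operatorname{len}(\gamma)\ge\|z\|-\eta'. \tag{13}$$

Suppose $j,j'\in\mathbb Z^n$ and $j'-j=(\ell,x)$, with $1\le\ell\le N$ and $|x|\le\ell$. Apply (G4) with $w=\rho x/\ell$ and an integer heading within $1$ of $w$. This gives a path between vertices placed at $\sigma j$ and $\sigma j'$, of length at most
$$\|\sigma j'-\sigma j\|+E'. \tag{14}$$
Choose one such path for each pair. Discard all vertices and edges not on the chosen paths.

An edge $e$ on a chosen path has $c_w(e)\le E+2\eta$, by the defect bound for the parts before and after it. So (4) gives
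$$|v(e)-w|^2\le\kappa(E+3\eta),\qquad c(e)\le L^\rho(v(e))+E+2\eta .$$
For large $\rho$ it follows that $|v(e)|\le2\rho$. Thus the lengths and displacements of the remaining edges are bounded independently of $N$. The remaining headings have norm at most $2\rho+1$. By (G2), the number of vertices in each cube $\sigma(j+[0,1)^n)$ is also bounded independently of $N$.

Let $c_0=\min_v\|(1,v)\|>0$. Take $\rho$ so large that $c_0\sigma\ge4\eta'$ and that $\|(0,y)\|\le c_0$ whenever $|y|\le2/\rho$. By (13), all edge lengths are positive.

Now allow edges to be traversed in both directions. We claim that every walk with displacement $z$ has length at least
$$\|z\|-2\eta'. \tag{15}$$

Choose a linear functional $f\le\|\cdot\|$ with $f(z)=\|z\|$. Define the *slack* of a step with displacement $y$ to be $\|y\|-f(y)\ge0$. Split the walk into maximal runs, each traversed entirely forward or entirely backward.

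Apply (13) to the first step of a run and to the rest of that run. Do the same with the last step, and average. This shows that the length of the run, minus the value of $f$ on its displacement, is at least
$$\tfrac12(\text{slack of first step}+\text{slack of last step})-2\eta' .$$

Let $y,y'$ be consecutive steps at which the direction reverses. By (G1), $y+y'$ has time coordinate zero and position of maximum norm at most $2\sigma/\rho$. So their slacks sum to at least
$$\|y\|+\|y'\|-\|y+y'\|\ge c_0\sigma\ge4\eta' .$$
Each reversal therefore pays for one term $-2\eta'$. Summing over the runs proves (15).

### 4.2. Joining the directions and passing to the limit

Take the disjoint union of the $n$ undirected graphs just constructed, one for each time coordinate. For each $j\in\mathbb Z^n$ add a *hub* $o_j$ at $\sigma j$. Join it to every other vertex in $\sigma(j+[0,1)^n)$ by an edge of a fixed integer length $H$. Choose $H$ to be at least $\eta'$ plus the diameter of this cube in the given norm.

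By (15), a path between two hubs with no hub in its interior has length at least the norm of its displacement. By the triangle inequality, the same holds for every path between hubs. For an upper bound, take as time a coordinate in which $j$ and $j'$ differ most, and use (14). The resulting graph $\Gamma_N$ therefore satisfies
$$\sigma\|j-j'\|\ \le\ d_{\Gamma_N}(o_j,o_{j'})\ \le\ \sigma\|j-j'\|+E'+2H. \tag{16}$$
The lower bound holds for all $j,j'$, and the upper bound holds when $|j-j'|\le N$.

Among parallel edges keep only a shortest one. By adding vertices joined only to their hub, we may give all the $\Gamma_N$ the same vertex set $\mathbb Z^n\times I$, where $I$ is finite and one fixed element of $I$ marks the hubs. Edges join cubes at bounded distance, and their lengths lie in a fixed finite set of positive integers.

By a diagonal argument, there is a sequence $N\to\infty$ along which the presence and length of every possible edge are eventually constant. Let $\Gamma_\infty$ be the limit graph.

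Every finite path in $\Gamma_\infty$ occurs in some $\Gamma_N$, so the lower bound in (16) persists. For fixed $j,j'$, the paths giving the upper bound have boundedly many edges, so they stay in a fixed finite vertex set. Hence the upper bound persists too. Thus $\Gamma_\infty$ satisfies (16) for all $j,j'$. It has finite maximum degree $\delta$, and every non-hub vertex is adjacent to its hub.

### 4.3. Unit edges, degree three, and the vertex set $\mathbb Z^n$

Let $A\ge4\delta+1$ be an integer. Replace each vertex $a$ of $\Gamma_\infty$ by the following unweighted *gadget*.

For each edge $e$ at $a$, take a path with $\delta$ edges, called a *stem*, and designate one of its ends as the *root* for $e$. Join each pair of stems by a new path, called a *link*. Links are attached at non-root vertices, with at most one link at each vertex. Choose the length of each link so that the route through it between the two roots has exactly $A-1$ edges.

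Each link has at least $A-1-2\delta$ edges, so a route using two links has at least $A-1$ edges. Hence distinct roots are at distance exactly $A-1$ within the gadget.

For each edge $e=ab$ of $\Gamma_\infty$, join its roots in the gadgets of $a$ and $b$ by a path with $A\operatorname{len}(e)-A+1$ edges. The resulting graph is simple and has maximum degree three, and roots have degree two. A shortest path between two distinct gadgets alternately traverses one of these joining paths and crosses a gadget between distinct roots. So the distance between the gadgets of distinct vertices $a,b$ is exactly
$$A\,d_{\Gamma_\infty}(a,b)-A+1. \tag{17}$$

Assign to $j\in\mathbb Z^n$ the gadgets of all vertices in $\{j\}\times I$. Assign the interior of each joining path to the index of one of its two ends. Each $j$ receives at most $C_1A$ vertices, where $C_1$ does not depend on $A$. Since $n\ge2$, we can fix $A$ so that $C_1A\le(A\sigma)^n$.

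Attach a pendant path at a root of the gadget of $o_j$, so that exactly $(A\sigma)^n$ vertices are assigned to $j$. This changes no existing distance and keeps all degrees at most three. Identify the vertices assigned to $j$ bijectively with the points of
$$\mathbb Z^n\cap A\sigma\bigl(j+[0,1)^n\bigr).$$
This defines a simple unweighted graph $\Gamma$ on $\mathbb Z^n$.

Every vertex assigned to $j$ is within bounded graph distance of all vertices in the gadget of $o_j$, and within bounded norm distance of $A\sigma j$. If $p$ and $p'$ are assigned to $j$ and $j'$, then (16) and (17) give
$$d_\Gamma(p,p')=A\sigma\|j-j'\|+O(1)=\|p-p'\|+O(1),$$
with constants independent of $p$ and $p'$. This proves Theorem 1. ∎
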